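\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rad}{\operatorname{rad}}

\title{\bf Hadamard matrices of order $8n$ from quadratic forms and weighing matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that Hadamard matrices of orders $4a$ and $4b$ yield one of order $8abw$ for every positive integer $w$ with $w^{11}\le\min(a,b)$. It follows that $8n$ is the order of a Hadamard matrix whenever $n$ is at least the $73$rd power of the product of its distinct prime factors. In particular, the Hadamard conjecture holds for all but finitely many multiples of $8$ whose prime factors lie in a given finite set, and it holds for $8n^k$ for every $n$ and every $k\ge73$. Earlier asymptotic existence theorems require a power of $2$ that grows with the odd part of the order. Our method does not reach orders congruent to $4$ modulo $8$.

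\medskip
\noindent{\bf Mathematics Subject Classification: 05B20, 05B10, 05C70}

\medskip
\noindent{\bf Keywords and Phrases: Asymptotic existence, conference matrix, cyclotomy, edge-decomposition, Hadamard matrix, quadratic form, weighing matrix.}
\end{abstract}

\section{Introduction}

A {\em weighing matrix} $W(m,w)$ of {\em order} $m$ and {\em weight} $w$ is an $m\times m$ matrix $W$ with entries in $\{0,1,-1\}$ such that
\[
WW^T=wI_m.
\]
Every row and every column then has $w$ nonzero entries. The {\em support} of a row is the set of columns in which it is nonzero. The standard example comes from cyclotomy of order two. For an odd prime power $q$, Paley \cite{Paley} used the quadratic character of $\F_q$ to build a $W(q+1,q)$ with zero diagonal, which is symmetric when $q\equiv1\pmod 4$. It is called the {\em Paley conference matrix}.

A $W(m,m)$ is a {\em Hadamard matrix}. The smallest nontrivial one is $H_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$, and a Kronecker product of Hadamard matrices is again Hadamard. The Hadamard conjecture asserts that there is a Hadamard matrix of every order divisible by $4$. The recent survey \cite{survey} describes the known constructions and gives $2396$ as the smallest open order.

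The general existence results are asymptotic. Seberry \cite{Seberry} proved that for each odd $v$ there is a Hadamard matrix of order $2^tv$ once $t$ exceeds roughly $2\log_2v$. Later work \cite{Craigen,CHK,Livinskyi,DuJiang} reduced the constant in front of $\log_2 v$. In all these theorems $v$ is absorbed by a power of $2$, whose exponent is unbounded as $v$ varies. This leaves open whether the asymptotic theorem holds with an odd prime $p$ in place of $2$. That is, {\em is there an absolute constant $c$ such that, for all $v$ and $p$, Hadamard matrices of order $2^cvp^t$ exist for all large $t$?}

Product constructions keep the power of $2$ small, but they need an ingredient for each factor. Cooper and Wallis \cite{CW} need $T$-matrices and Williamson-type matrices. Craigen, Seberry and Zhang \cite{CSZ} obtain order $16abcd$ from Hadamard matrices of orders $4a$, $4b$, $4c$, $4d$. The construction closest to ours is that of Agaian \cite{Agaian}.

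\begin{construction}\label{agaian}
Let $H$ and $K$ be Hadamard matrices of orders $4a$ and $4b$, and put $V=\frac12K(I_{2b}\otimes H_2)$. Cut $H$ and $V$ into pairs of consecutive columns,
\[
H=(H^{(1)},\dots,H^{(2a)}),\qquad V=(V^{(1)},\dots,V^{(2b)}).
\]
The block matrix with $H^{(i)}(V^{(j)})^T$ in position $(j,i)$ is a Hadamard matrix of order $8ab$.
\end{construction}

We show that a third factor can be inserted into Construction~\ref{agaian} with no ingredient of its own and no further power of $2$.

\begin{theorem}\label{product}
Let $a,b,w$ be positive integers with $a,b\ge w^{11}$. If there are Hadamard matrices of orders $4a$ and $4b$, then there is a Hadamard matrix of order $8abw$.
\end{theorem}

Write $\rad(n)$ for the product of the distinct primes dividing $n$. Theorem~\ref{product} leads to the following unconditional result.

\begin{theorem}\label{main}
If $n\ge\rad(n)^{73}$, then there is a Hadamard matrix of order $8n$. In particular, Hadamard matrices exist of the following orders:
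\begin{enumerate}
\item[(1)] $8vp^t$, for every $v\ge1$, every prime $p$ and every $t$ with $p^t\ge(pv)^{73}$;
\item[(2)] $8n^k$, for every $n\ge1$ and every $k\ge73$;
\item[(3)] all but finitely many multiples of $8$ whose prime factors lie in a given finite set.
\end{enumerate}
\end{theorem}

Part (1) answers the question above with $c=3$. We know of no earlier result that gives any of (1)--(3), even with $8$ replaced by a larger fixed power of $2$. The Hadamard conjecture predicts that $8$ can be replaced by $4$. We do not prove this, and Remark~\ref{parity} shows where the method stops.

One step of our proof loosely resembles an idea of Feng, Wen, Xiang and Yin \cite{FWXY}. They pull the cyclotomic classes of a finite field back along a nonsingular quadratic form. This splits the edges of a complete graph into pieces whose spectra are simple enough for the pieces to be recombined freely. In our setting, the level sets of a hyperbolic quadratic form spread copies of the Paley conference matrix over the edges of a complete bipartite graph. We then enlarge this decomposition, and replace its edges by the blocks of Construction~\ref{agaian}.

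The decompositions we need are the following. A {\em layout of weight $w$ and type $(r,c)$} is a weighing matrix $M$ of weight $w$, together with a labelling of its rows by a set of $rw$ labels and of its columns by a set of $cw$ labels, such that
\begin{quote}
for each row label and each column label, exactly one nonzero entry of $M$ carries both labels.
\end{quote}
Thus the nonzero entries of $M$ correspond to the edges of the complete bipartite graph $K_{rw,cw}$. The rows with a given label contain $cw$ nonzero entries in all, so there are $c$ such rows. Likewise each column label is carried by $r$ columns, and $M$ has order $rcw$.

To pass from Theorem~\ref{product} to Theorem~\ref{main} we need Hadamard matrices whose orders involve prescribed primes. They are supplied by the following theorem, which combines work of Turyn \cite{Turyn}, Xia \cite{Xia}, Wilson and Xiang \cite{WX}, and Chen \cite{Chen}. It is usually stated as the existence of a reversible Hadamard difference set in $\Z_2^2\times G$, for an abelian group $G$ of order $m^4$; see also \cite{MuX}, and \cite{MoX} for a treatment by uniform cyclotomy.

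\begin{theorem}\label{seeds}
For every odd $m\ge1$ there are four symmetric, pairwise commuting $\pm1$-matrices of order $m^4$ whose squares add up to $4m^4I$. Consequently there is a Hadamard matrix of order $4m^4$ for every $m\ge1$.
\end{theorem}

Section 2 proves that layouts exist for all sufficiently large types $(r,c)$ with $4\mid rc$, with a bound polynomial in $w$. Section 3 deduces Theorems~\ref{product} and~\ref{main}, and an analogue for complex Hadamard matrices.

\section{Layouts from quadratic forms and conference matrices}

We begin with some facts about weighing matrices. Direct sums of weighing matrices of the same weight are weighing matrices, and Kronecker products multiply both orders and weights. If $A_1,\dots,A_4$ are symmetric and commute, then the {\em Williamson array}
\begin{equation}\label{will}
W=\begin{pmatrix}
A_1&A_2&A_3&A_4\\
-A_2&A_1&-A_4&A_3\\
-A_3&A_4&A_1&-A_2\\
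-A_4&-A_3&A_2&A_1
\end{pmatrix}
\end{equation}
satisfies $WW^T=I_4\otimes(A_1^2+A_2^2+A_3^2+A_4^2)$. We also use the theorem of Wallis and Whiteman \cite{WW} that a circulant $W(q^2+q+1,q^2)$ exists for every prime power $q$.

The next lemma is of a familiar kind (cf.\ \cite{GS}). We give the proof because we need the bounds.

\begin{lemma}\label{gadgets}
Let $w\ge3$ be odd.
\begin{enumerate}
\item[(1)] There is a $W(2^s,w)$ with $4\le2^s\le w^2$.
\item[(2)] There is a $W(4\mu,w)$ with $\mu$ odd and $\mu\le w^{9/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $W$ is a $W(m,k)$, then
\[
H_2\otimes W\qquad\text{and}\qquad\begin{pmatrix}W&I\\-I&W^T\end{pmatrix}
\]
are a $W(2m,2k)$ and a $W(2m,k+1)$. So a $W(m,k)$ gives a $W(2m,2k)$ and a $W(4m,2k+1)$. Starting from a $W(1,1)$, induction produces for each $k\ge1$ a weighing matrix of weight $k$ whose order is a power of $2$ not exceeding $k^2$. For $k=w$ the order is at least $w\ge3$, hence at least $4$.

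(2) Reversing the order of the rows of a circulant matrix makes it symmetric. Hence for each prime $q$ there is a symmetric $W(q^2+q+1,q^2)$, and its order is odd and at most $q^3$. Taking Kronecker products, we obtain for each $k\ge1$ a symmetric weighing matrix of weight $k^2$ and odd order at most $k^3$. For $k=0$ we use the $1\times1$ zero matrix.

By the three-square theorem, $w$ or $w-1$ is a sum of three squares. So $w=k_1^2+k_2^2+k_3^2+k_4^2$ with all $k_j\ge0$ and $k_4\le1$. Let $B_j$ be the matrix just described for $k_j$, let $n_j$ be its order, and let $A_j$ be obtained from $I_{n_1}\otimes I_{n_2}\otimes I_{n_3}\otimes I_{n_4}$ by replacing the $j$th factor with $B_j$. The $A_j$ are symmetric and commute, and $A_j^2=k_j^2I$. Therefore (\ref{will}) is a $W(4\mu,w)$ with $\mu=n_1n_2n_3n_4$. This number is odd, and it is at most $w^{9/2}$ because $n_4=1$ and $n_j\le w^{3/2}$ for $j\le3$.
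\end{proof}

Layouts can be combined in three elementary ways.

\begin{lemma}\label{closure}
Suppose that there is a layout of weight $w$ and type $(r,c)$.
\begin{enumerate}
\item[(1)] There is a layout of weight $w$ and type $(c,r)$.
\item[(2)] If there is a layout of weight $w$ and type $(r',c)$, then there is one of type $(r+r',c)$. The same holds with the two coordinates interchanged.
\item[(3)] If there is a layout of weight $w'$ and type $(r',c')$, then there is one of weight $ww'$ and type $(rr',cc')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), transpose. For (2), give the two layouts disjoint sets of row labels and the same set of column labels, and form their direct sum. For (3), form the Kronecker product and label its rows and columns by pairs of labels.
\end{proof}

Our first layouts come from a quadratic form.

\begin{lemma}\label{quadratic}
For every odd prime power $q$ there is a layout of weight $q$ and type $(q+1,q)$. Hence for every odd $w\ge3$ there is a layout of weight $w$ and type $(\sigma,w)$ for some $\sigma\le w^2$.
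\end{lemma}

\begin{proof}
Let $C$ be the Paley conference matrix, with rows and columns indexed by $\Omega=\F_q\cup\{\infty\}$. The support of row $x$ is $\Omega\setminus\{x\}$. Consider the hyperbolic quadratic form
\[
Q(\lambda,\gamma)=\lambda_1\gamma_1+\lambda_2\gamma_2
\]
on $\F_q^2\times\F_q^2$. For $x,y\in\F_q$ put $\lambda(x)=(1,x)$ and $\varphi(y)=(y,0)$, and put $\lambda(\infty)=(1,0)$ and $\varphi(\infty)=(0,1)$. Then $Q(\lambda(x),\varphi(y))=y$ for all $x\in\Omega$ and $y\in\F_q$, while $Q(\lambda(x),\varphi(\infty))=x$ for $x\in\F_q$. It follows that for every $x\in\Omega$ the map
\begin{equation}\label{bij}
\Omega\setminus\{x\}\longrightarrow\F_q,\qquad y\longmapsto Q(\lambda(x),\varphi(y))
\end{equation}
is a bijection.

Let $M$ be the direct sum of copies $C_\gamma$ of $C$, one for each $\gamma\in\F_q^2$. Give row $x$ of $C_\gamma$ the label $(x,Q(\lambda(x),\gamma))\in\Omega\times\F_q$, and give column $y$ of $C_\gamma$ the label $\gamma+\varphi(y)\in\F_q^2$. A nonzero entry with labels $(x,s)$ and $\delta$ is specified by an element $y\ne x$ of $\Omega$ such that $\gamma=\delta-\varphi(y)$ satisfies $Q(\lambda(x),\gamma)=s$. This condition reads
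\[
Q(\lambda(x),\varphi(y))=Q(\lambda(x),\delta)-s,
\]
and by (\ref{bij}) it has exactly one solution $y$. There are $(q+1)q$ row labels and $q^2$ column labels, so $M$ is a layout of type $(q+1,q)$.

If $w=p_1\cdots p_k$ with the $p_i$ prime, then Lemma~\ref{closure}(3) gives a layout of weight $w$ and type $(\sigma,w)$, where $\sigma=\prod_i(p_i+1)\le w^2$.
\end{proof}

Lemma~\ref{closure} alone produces only types that inherit divisibility properties from $\sigma$ and $w$. The following lemma removes this restriction. It fills the zero positions of an arbitrary weighing matrix with layouts that are already available.

\begin{lemma}\label{step}
Let $W$ be a $W(m,w)$ whose rows are partitioned into sets of size $t$, so that rows in the same set have disjoint supports. If there is a layout of weight $w$ and type $(r,c)$ with $(c+t)w\ge m$, then there is a layout of weight $w$ and type $(mr/t,\,c+t)$.
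\end{lemma}

\begin{proof}
Choose a set $L$ of size $(c+t)w$ that contains the $m$ column indices of $W$. It will be the set of column labels. The row labels will be the pairs $(P,s)$, where $P$ is one of the $m/t$ sets of rows and $1\le s\le rw$. Let $N(P)\subseteq L$ be the union of the supports of the rows in $P$, so that $|N(P)|=tw$.

For each $P$, take a copy $M_P$ of the given layout. Use the $rw$ pairs $(P,s)$ as its row labels and the $cw$ elements of $L\setminus N(P)$ as its column labels. For each $s$, take a copy $W_s$ of $W$. Give its rows in $P$ the label $(P,s)$, and give its column $y$ the label $y$. Let $M$ be the direct sum of all the $M_P$ and all the $W_s$. This is a weighing matrix of weight $w$.

The label $(P,s)$ occurs only in $M_P$ and in $W_s$. If $y\in N(P)$, then $W_s$ has exactly one nonzero entry with labels $(P,s)$ and $y$, because the rows in $P$ have disjoint supports, and $M_P$ has none. If $y\in L\setminus N(P)$, then $W_s$ has none and $M_P$ has exactly one. So $M$ is a layout with $(m/t)rw$ row labels and $(c+t)w$ column labels.
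\end{proof}

For $t=1$ the hypothesis on the rows of $W$ always holds. We can now prove the main result of this section.

\begin{theorem}\label{layouts}
Let $w\ge3$ be odd. If $r,c\ge5w^{10}$ and $4\mid rc$, then there is a layout of weight $w$ and type $(r,c)$.
\end{theorem}

\begin{proof}
Call a pair {\em good} if it is the type of a layout of weight $w$. We use parts (1) and (2) of Lemma~\ref{closure} without further mention. We also use the fact that, for coprime positive integers $x$ and $y$, every integer at least $(x-1)(y-1)$ is a nonnegative integer combination of $x$ and $y$. Let $m_1=2^s$ and $m_2=4\mu$ be the orders given by Lemma~\ref{gadgets}. Since $w\ge3$, we have
\[
4\le m_1\le w^2,\qquad m_2\le4w^{9/2}\le w^6.
\]

\medskip
\noindent{\bf Step 1.} By Lemma~\ref{quadratic}, $(\sigma,w)$ is good for some $\sigma\le w^2$. Put $\rho=m_1\sigma$, so that $4\mid\rho$ and $\rho\le w^4$. Then $(\rho,w)$ is good. As $(w+1)w\ge m_1$, Lemma~\ref{step} with $m=m_1$ and $t=1$ shows that $(\rho,w+1)$ is good too. Hence $(\rho,c)$ is good for every $c\ge w^2$. Transposing and adding, we find that
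\begin{equation}\label{step1}
(r,j\rho)\ \text{is good for all $r\ge w^2$ and all $j\ge1$.}
\end{equation}

\medskip
\noindent{\bf Step 2.} Let $c_1$ be a multiple of $\rho$ with $w^5\le c_1<w^5+w^4$. Let $m\in\{m_1,m_2\}$ and $r\ge w^2$. By (\ref{step1}), both $(r,c_1)$ and $(mr,c_1)$ are good. As $(c_1+1)w\ge m$, Lemma~\ref{step} with $t=1$ shows that $(mr,c_1+1)$ is good. Since $c_1^2\le(\frac43w^5)^2\le2w^{10}$, it follows that $(mr,c)$ is good for every $c\ge2w^{10}$.

The integers $m_1/4$ and $\mu$ are coprime. So every multiple of $4$ that is at least $(m_1+m_2)w^2+m_1\mu$ has the form $m_1r_1+m_2r_2$ with $r_1,r_2\ge w^2$. This lower bound is at most $3w^8\le2w^{10}$. Therefore
\begin{equation}\label{step2}
(r,c)\ \text{is good if $r,c\ge2w^{10}$ and one of $r,c$ is divisible by $4$.}
\end{equation}

\medskip
\noindent{\bf Step 3.} It remains to treat $r\equiv c\equiv2\pmod4$. Let $W$ be the direct sum of three copies of a $W(4\mu,w)$, arranged cyclically. Match the first $2\mu$ rows of each copy with the last $2\mu$ rows of the next. This partitions the rows of $W$ into pairs with disjoint supports.

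Let $c_2$ be a multiple of $\rho$ with $w^6\le c_2<w^6+w^4$. The pair $(w^2,c_2)$ is good by (\ref{step1}), and $(c_2+2)w\ge3w^6\ge12\mu$. Lemma~\ref{step} with $m=12\mu$ and $t=2$ now shows that
\[
(6\mu w^2,\ c_2+2)
\]
is good. Both coordinates are congruent to $2$ modulo $4$, and both are at most $w^9$. Replacing each by a suitable odd multiple, we obtain a good pair $(r_0,c_0)$ with
\[
r_0\equiv c_0\equiv2\pmod4,\qquad 2w^{10}\le r_0,c_0\le3w^{10}.
\]

Now let $r,c\ge5w^{10}$ with $r\equiv c\equiv2\pmod4$. Then $r-r_0$ and $c-c_0$ are multiples of $4$ and are at least $2w^{10}$. By (\ref{step2}), the pairs $(r_0,c-c_0)$ and $(r-r_0,c)$ are good. The first of these and $(r_0,c_0)$ give $(r_0,c)$. Adding the second gives $(r,c)$.
\end{proof}

\begin{remark}
(1) When $w\equiv3\pmod4$ the condition $4\mid rc$ is necessary. Indeed, a layout has order $rcw$, and a weighing matrix whose weight is not a sum of two squares has order divisible by $4$ (see \cite{GS}).

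(2) Theorem~\ref{layouts} is related to the graph decomposition results of Wilson \cite{Wilson} and H\"aggkvist \cite{Haggkvist}, and Lemma~\ref{step} is a variant of the hole-filling arguments common in design theory. The polynomial bound comes from the small layouts of Lemma~\ref{quadratic}. We have not tried to minimize the exponent.
\end{remark}

\section{Hadamard matrices from layouts}

Constructions that assemble a large orthogonal matrix from products of columns of two smaller ones go back to Kharaghani \cite{Kharaghani} and to Craigen's method of weaving \cite{weaving}. The device of replacing two columns of a Hadamard matrix by half their sum and half their difference is taken from \cite{Agaian,CSZ}. What we add is a weighing matrix between the two factors. The layout condition ensures that each block of the product receives exactly one term.

\medskip
\noindent{\bf Proof of Theorem~\ref{product}.}
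Kronecker multiplication by $H_2$ doubles the order of a Hadamard matrix, so we may replace $w$ by its odd part. The case $w=1$ is Construction~\ref{agaian}. Assume therefore that $w\ge3$ is odd. Then $2a,2b\ge2w^{11}\ge5w^{10}$, and Theorem~\ref{layouts} provides a layout $M$ of weight $w$ and type $(2b,2a)$.

Permute the rows and columns of $M$ so that equal labels are consecutive. Then $M$ is a $2bw\times2aw$ array of blocks $M_{\alpha\beta}$. Each block has size $2a\times2b$ and contains exactly one nonzero entry.

Let $H$, $K$, $V$, $H^{(i)}$ and $V^{(j)}$ be as in Construction~\ref{agaian}. We have $VV^T=2bI_{4b}$. The two columns of $V^{(j)}$ are half the sum and half the difference of two columns of $K$. So every row of $V^{(j)}$ has exactly one nonzero entry, and that entry is $\pm1$. Define
\begin{equation}\label{X}
X=(I_{2bw}\otimes H)\,(M\otimes I_2)\,(I_{2aw}\otimes V)^T.
\end{equation}
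Each of the three factors has order $8abw$ and is a scalar multiple of an orthogonal matrix. Hence
\[
XX^T=4a\cdot w\cdot2b\,I=8abw\,I.
\]

It remains to check the entries. The $(\alpha,\beta)$ block of $X$ is $H(M_{\alpha\beta}\otimes I_2)V^T$. If the nonzero entry of $M_{\alpha\beta}$ is $\varepsilon=\pm1$, in position $(i,j)$, then this block equals $\varepsilon H^{(i)}(V^{(j)})^T$. By the property of $V^{(j)}$ noted above, every column of the block is a column of $H$ or the negative of one. So all entries of $X$ are $\pm1$, and $X$ is a Hadamard matrix of order $8abw$.\qed

\medskip
To apply Theorem~\ref{seeds} we factor $n$ as follows.

\begin{lemma}\label{factor}
If $n\ge\rad(n)^{73}$, then $n=wx^4y^4$ for some positive integers $w,x,y$ with $x^4,y^4\ge w^{11}$.
\end{lemma}

\begin{proof}
The case $n=1$ is trivial, so let $R=\rad(n)\ge2$. Write $n=wm^4$, where $w$ is not divisible by the fourth power of any prime. Then $w\le R^3$, and so $m^4\ge R^{70}$. With $T=R^{33/4}$, this says that $m\ge T^2R$.

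Multiply the prime factors of $m$ together one at a time, with multiplicity, and let $x$ be the first partial product that is at least $T$. Each prime factor is at most $R$, so $x<TR$. Hence $y=m/x>T$. Both $x^4$ and $y^4$ are therefore at least $R^{33}\ge w^{11}$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
Write $n=wx^4y^4$ as in Lemma~\ref{factor}. Theorem~\ref{seeds} gives Hadamard matrices of orders $4x^4$ and $4y^4$. Theorem~\ref{product}, with $a=x^4$ and $b=y^4$, then gives one of order $8n$.

Part (1) follows because $\rad(vp^t)\le pv$, and part (2) because $\rad(n^k)\le n$. For part (3), if all prime factors of $n$ lie in a finite set $S$, then $\rad(n)\le\prod_{p\in S}p$. So the hypothesis fails for only finitely many such $n$.\qed

\begin{remark}\label{parity}
(1) The product of the primes up to $P$ is at most $4^P$, and $73\log4<102$. So Theorem~\ref{main} applies to every $n$ whose prime factors are all at most $(\log n)/102$.

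(2) The matrix (\ref{X}) has the form $(I_k\otimes H)G$, where $k=2bw$ and $G$ is a weighing matrix of weight $k$. The rows of $G$ fall into $k$ groups of $4a$, and each column has exactly one nonzero entry in each group. An order congruent to $4$ modulo $8$ would need $k$ to be odd. Then $GG^T\equiv I\pmod2$, so $G$ would be invertible modulo $2$. But the rows in each group add up to the all-one vector modulo $2$, which forces $k=1$. Replacing $8$ by $4$ therefore requires a construction of a different shape.
\end{remark}

Finally, we turn to {\em complex Hadamard matrices}. These are the square matrices $X$ of order $m$ with entries in $\{\pm1,\pm i\}$ and $XX^*=mI$. They are conjectured to exist for every even order (see \cite{TurynComplex}). The same layouts give the following case of that conjecture.

\begin{corollary}
If $n\ge\rad(n)^{73}$, then there is a complex Hadamard matrix of order $4n$.
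\end{corollary}

\begin{proof}
We first recall how Theorem~\ref{seeds} gives a complex Hadamard matrix of order $2m^4$. For odd $m$, let $A_1,\dots,A_4$ be the matrices of that theorem, and put
\[
Y=\tfrac12\big((A_1+A_2)+i(A_1-A_2)\big),\qquad Z=\tfrac12\big((A_3+A_4)+i(A_3-A_4)\big).
\]
The matrices $Y,Z,Y^*,Z^*$ commute and have entries in $\{\pm1,\pm i\}$, and $YY^*+ZZ^*=2m^4I$. So $\left(\begin{smallmatrix}Y&Z\\-Z^*&Y^*\end{smallmatrix}\right)$ is a complex Hadamard matrix of order $2m^4$. For even $m$, take Kronecker products with $H_2$.

Now write $n=wx^4y^4$ as in Lemma~\ref{factor}, put $a=x^4$ and $b=y^4$, and let $H$ and $K$ be complex Hadamard matrices of orders $2a$ and $2b$. As in the proof of Theorem~\ref{product}, we may replace $w$ by its odd part. If $w=1$, then $H\otimes K$ has the required order. Otherwise let $M$ be a layout of weight $w$ and type $(2b,2a)$, arranged in blocks as before, and put
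\[
X=(I_{2bw}\otimes H)\,M\,(I_{2aw}\otimes K)^*.
\]
This matrix has order $4abw$ and satisfies $XX^*=4abw\,I$. Each of its blocks is $\pm hk^*$ for some column $h$ of $H$ and some column $k$ of $K$, so its entries lie in $\{\pm1,\pm i\}$.
\end{proof}

\end{document}
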